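\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\MT}{{\rm MT}}

\begin{document}
\title[Hodge classes on products of $K3$ surfaces]
{Every Hodge class on a product of two $K3$ surfaces with multiplication
by $\sqrt{-1}$ or $\sqrt{-3}$ is algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge conjecture for the product of two complex projective
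$K3$ surfaces, of any Picard number, whenever the endomorphism field of the
transcendental Hodge structure of one of them contains $\sqrt{-1}$ or
$\sqrt{-3}$. The surfaces need not be isogenous. We also treat certain
products with arbitrarily many factors, and show that Hodge similitudes of
multiplier $2$ are algebraic in Picard number at least $9$.
\end{abstract}
\maketitle
\sloppy
\tableofcontents

\section{Introduction}

In this paper $K3$ surfaces are complex and projective, and cohomology has
rational coefficients. The transcendental space $T(S)$ of a $K3$ surface $S$
is the orthogonal complement of the divisor classes in $H^2(S)$. It is an
irreducible Hodge structure of dimension $22-\rho(S)$. Its algebra $E(S)$ of
Hodge endomorphisms is a number field, which we embed in $\CC$ by its action
on $H^{2,0}(S)$. By Zarhin \cite{Za} this field is totally real or CM, and
complex conjugation is adjunction for the intersection form. The Hodge
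conjecture for $S\times S'$ amounts to the algebraicity of all morphisms of
Hodge structures $T(S)\to T(S')$.

Two $K3$ surfaces are {\it isogenous} if there is a Hodge isometry
$T(S)\to T(S')$. By Witt's theorem such an isometry extends to a Hodge
isometry of $H^2$. Buskin \cite{Bu}, following work of Mukai and Nikulin,
proved that it is always algebraic; a second proof is due to Huybrechts
\cite{Hu2}. This settles the conjecture for $S\times S$ when $E(S)$ is a CM
field. It does not settle it for $S\times S'$, even in the CM case, because
$T(S)$ and $T(S')$ can be isomorphic without being Hodge isometric, see
Example \ref{example}. Our main result removes the restriction to
isometries for two imaginary quadratic fields and all their extensions.

\begin{thm}\label{main}
Let $S,S'$ be $K3$ surfaces. If $E(S)$ contains $\sqrt{-1}$ or $\sqrt{-3}$,
then every Hodge class on $S\times S'$ is algebraic.
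\end{thm}

The proof is given in Section \ref{proofs}. The surfaces are not assumed to
have automorphisms, and their Picard number can be as small as $2$.

Algebraic classes that are not isometries were known mostly in large Picard
number. Varesco \cite{Va} showed that Hodge similitudes are algebraic when
the Kuga--Satake correspondences are. Floccari \cite{Fl} proved the latter
property when $T(S)$ embeds in $U^{3}\oplus\langle -m\rangle$, where $U$ is
the hyperbolic plane and $m>0$; this forces $\rho\geqslant16$. The work
closest to Theorem \ref{main} concerns varieties with non-symplectic
automorphisms. Van Geemen \cite{vG} introduced the half twist, on which our
proof rests. Geometric realizations of it were studied by van Geemen and
Izadi \cite{vGI}, and the motives of nine-dimensional families of $K3$
surfaces with an automorphism of order three by Bolognesi and Laterveer
\cite{BL}.

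Let $K$ be $\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$, and let $J$ be an elliptic
curve with complex multiplication by $K$. The proof has four ingredients.

1) If $K\subset E(S)$, then one half of $T(S)\otimes H^1(J)$ has Hodge types
$(2,1)$ and $(1,2)$ only. Theorem \ref{main} follows if this half always
comes from the $H^1$ of a curve by an algebraic correspondence
(Lemma \ref{criterion}).

2) Every $S$ with $K\subset E(S)$ is isogenous to a member of one explicit
family of elliptic $K3$ surfaces (Proposition \ref{universal}). By Buskin's
theorem it suffices to treat that family.

3) For $K=\QQ(\sqrt{-3})$ the members of the family are dominated by products
of curves, and the assertion in 1) is classical (Proposition \ref{eisenstein}).

4) For $K=\QQ(\sqrt{-1})$ the elliptic fibrations are not isotrivial. We
replace the abelian surfaces in the pencil $S\times J\to\PP^1$ by their Inose
$K3$ surfaces \cite{In}. The resulting threefold is a double cover of a
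uniruled one, which carries exactly the required half of the cohomology
(Proposition \ref{gauss}). Passing to an isogenous fibration in this way is
in the spirit of Bloch, Kas and Lieberman \cite{BKL}.

We say that $S$ is {\it of CM type} if $\dim_{E(S)}T(S)=1$. The Hodge
conjecture for all abelian varieties of CM type is the main theorem of the
recent preprint \cite{O1}. We use it for the next statement and nowhere else.

\begin{thm}\label{many}
Let $A$ be an abelian variety of CM type, and let $S_1,\dots,S_k$ be $K3$
surfaces. Suppose that for each $j$ either
\begin{itemize}
\item[(i)] $S_j$ is of CM type and $E(S_j)$ contains $\sqrt{-1}$ or
$\sqrt{-3}$, or
\item[(ii)] $E(S_j)=\QQ(\sqrt{-3})$.
\end{itemize}
Then the Hodge conjecture holds for $S_1\times\dots\times S_k\times A$.
\end{thm}

The density argument behind 2) also applies without complex multiplication.
A {\it Hodge similitude of multiplier} $\lambda$ is a Hodge isomorphism
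$\varphi$ with $(\varphi x,\varphi y)=\lambda(x,y)$.

\begin{thm}\label{similitudes}
A Hodge similitude $T(S)\to T(S')$ is algebraic if it has multiplier $2$ and
$\rho(S)\geqslant9$, or if it has multiplier $3$ or $6$ and
$\rho(S)\geqslant13$.
\end{thm}

Varesco \cite{Va} treated the multipliers $p=2,3$ for surfaces isogenous to
one with a symplectic automorphism of order $p$. That condition is automatic
for $\rho\geqslant11$, respectively $\rho\geqslant15$. We use instead $K3$
components of fixed loci in deformations of Hilbert schemes, which were
studied in \cite{BO,CGKK,KMO}.

\begin{cor}
The Hodge conjecture holds for $S\times S$ if $E(S)=\QQ(\sqrt2)$ and
$\rho(S)\geqslant10$, and also if $E(S)$ is $\QQ(\sqrt3)$ or $\QQ(\sqrt6)$ and
$\rho(S)\geqslant14$.
\end{cor}

Indeed, a real element $\sqrt d\in E(S)$ is self-adjoint, so it is a
similitude of multiplier $d$.

These results fall short of the Hodge conjecture for an arbitrary product of
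two $K3$ surfaces. We prove nothing for a general CM field, nor for real
multiplication in small Picard number. A proof for all products was announced
in \cite{O2} and then withdrawn, and we make no use of it.

\section{Half twists: classical and motivic formulations}

Let $\M$ be the category of motives for homological equivalence generated by
curves, surfaces, abelian varieties and smooth hypersurfaces. These varieties
and their products satisfy the Lefschetz standard conjecture. Hence $\M$ is
semisimple and, with the usual change of signs, Tannakian, with Betti
cohomology as a fibre functor \cite{An}. We write $t(S)\subset h^2(S)$ for the
summand with realization $T(S)$.

Call a motive {\it of curve type} if it is a direct summand of $h^1(C)$ for a
smooth projective curve $C$, not necessarily connected. By the Lefschetz
$(1,1)$ theorem, every Hodge morphism between motives of curve type is
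algebraic.

From now on $K\subset\CC$ is $\QQ(i)$ or $\QQ(\omega)$, where
$\omega=e^{2\pi i/3}$, and $J$ is the curve $\eta^2=\xi^3+\xi$, respectively
$\eta^2=\xi^3+1$. Let $H$ be $h^1(J)$ with the action of $K$ that is given on
$H^{0,1}$ by the inclusion $K\subset\CC$. Let $\overline H$ be the same motive
with the conjugate action. We use the same letters for the realizations. For
motives or Hodge structures $M,N$ with an action of $K$, we denote by
$M\otimes_KN$ the summand of $M\otimes N$ on which the two actions agree. Thus
\begin{equation}\label{halves}
M\otimes H=(M\otimes_KH)\oplus(M\otimes_K\overline H).
\end{equation}
The summand $H\otimes_K\overline H$ of $h^2(J\times J)$ has type $(1,1)$, so it
is the Tate motive $K(-1)$. This gives an isomorphism
\begin{equation}\label{untwist}
(M\otimes_KH)\otimes_K\overline H\cong M(-1),
\end{equation}
functorial in $M$ both for motives and for Hodge structures.

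Suppose that $K\subset E(S)$. Then $i$, respectively $\omega$, acts on $T(S)$
as a Hodge isometry, so $K$ acts on $t(S)$ by Buskin's theorem. Since
$T^{2,0}\otimes H^{1,0}$ lies in the second summand of (\ref{halves}), the
first summand has Hodge types $(2,1)$ and $(1,2)$ only. Up to a Tate twist it
is van Geemen's half twist of $T(S)$.

\begin{defi}
We say that {\it the half twist of $S$ is algebraic} if the motive
$(t(S)\otimes_KH)(1)$ is of curve type.
\end{defi}

A Hodge isomorphism $T(S)\to T(S')$ identifies $E(S)$ and $E(S')$ as subfields
of $\CC$, so it is $K$-linear. By Buskin's theorem, the property just defined
therefore depends only on the isogeny class of $S$.

\begin{lem}\label{criterion}
If the half twists of $S$ and $S'$ are algebraic, then so is every Hodge
isomorphism $\varphi\colon T(S)\to T(S')$.
\end{lem}

\begin{proof}
Up to a Tate twist, $\varphi\otimes_K1_H$ is a Hodge morphism between motives
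of curve type, so it is algebraic. Tensor it with $\overline H$ and apply
(\ref{untwist}).
\end{proof}

We call a cohomology class {\it generically zero} if it vanishes on a dense
Zariski open subset.

\begin{lem}\label{generic}
Let $N\subset h^3(S\times J)$ be a submotive whose classes are all generically
zero. Then $N(1)$ is of curve type. In particular $N^{3,0}=0$.
\end{lem}

\begin{proof}
By \cite[Cor.~8.2.8]{De}, $N$ lies in the image of a Gysin morphism
$\bigoplus_j h^1(D_j)(-1)\to h^3(S\times J)$, with the $D_j$ smooth projective
surfaces. Each $h^1(D_j)$ embeds in the $h^1$ of a smooth hyperplane section.
The claim follows from the semisimplicity of $\M$.
\end{proof}

\section{Dense orbits}

All quadratic and hermitian spaces below are nondegenerate. Let $\Lambda$ be
the rational $K3$ lattice, and let $U^\perp\subset\Lambda$ be the complement of
a hyperbolic plane. We use three standard facts.
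\begin{itemize}
\item Hermitian spaces over $K$ are classified by rank, signature and
determinant in $\QQ^*/N(K^*)$ (Landherr).
\item A hermitian form $h$ over $K$ is determined up to isometry by the
quadratic form ${\rm Tr}_{K/\QQ}\,h$ (Jacobson).
\item For a connected linear algebraic group $G$ over $\QQ$, the group
$G(\QQ)$ is dense in $G(\RR)$.
\end{itemize}
See \cite[Ch.~10]{Sch} for the first two and \cite[Thm.~7.7]{PR} for the third.

If $K\subset E(S)$, the intersection form on $T(S)$ is the trace of a unique
hermitian form. Its signature is $(1,m-1)$, where $2m=22-\rho(S)\leqslant20$.
For a hermitian space $L$ of signature $(1,9)$, let $\mathbb B_L$ be the
nine-dimensional ball of positive lines in the summand of $L\otimes_\QQ\CC$ on
which $K$ acts by its inclusion in $\CC$.

\begin{lem}\label{hermitian}
Let $L$ be a hermitian space of signature $(1,9)$ with trace form isometric
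to $U^\perp$, and let $\Omega\subset\mathbb B_L$ be open and nonempty. If
$K\subset E(S)$, then some $K$-linear isometric embedding $T(S)\to L$ takes
$T^{2,0}$ to a point of $\Omega$.
\end{lem}

\begin{proof}
The real unitary group of $L$ is transitive on $\mathbb B_L$, so the rational
one has dense orbits. It is therefore enough to find one embedding.

If $m\leqslant9$, choose a negative definite hermitian space $N$ of rank $10-m$
and determinant $\det L/\det T(S)$. This is possible because that quotient has
sign $(-1)^{10-m}$. By Landherr's theorem $T(S)\oplus N\cong L$.

Let $m=10$ and write $K=\QQ(\sqrt{-d})$. The trace form of a hermitian space of
rank $m$ has determinant $d^m$ modulo squares. So the quadratic space $T(S)$
has square determinant, and its complement in $\Lambda$ is a plane of
determinant $-1$, that is, a hyperbolic plane. By Witt's theorem
$T(S)\cong U^\perp$ as quadratic spaces, and by Jacobson's theorem
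$T(S)\cong L$ as hermitian spaces.
\end{proof}

\begin{example}\label{example}
Suppose that $\rho(S)=2$ and $E(S)=K$, and let $a>0$ be rational. Multiplying
the hermitian form by $a$ changes none of Landherr's invariants. By the
surjectivity of the period map there is a $K3$ surface $S_a$ with a Hodge
similitude $T(S)\to T(S_a)$ of multiplier $a$. The Hodge isomorphisms
$T(S_a)\to T(S_b)$ have multipliers in $(b/a)N(K^*)$. Hence the surfaces $S_a$
fall into infinitely many isogeny classes, although their transcendental Hodge
structures are all isomorphic.
\end{example}

\begin{lem}\label{quadratic}
Let $M$ be a rational quadratic space of signature $(3,l)$, and suppose that
$\dim T(S)\leqslant l+2$. Then there is an integer $n\geqslant3$ such that the
images of $T^{2,0}$ under the isometric embeddings
$T(S)\to M\oplus\langle2-2n\rangle$ are dense in the period domain of
$M\oplus\langle2-2n\rangle$.
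\end{lem}

\begin{proof}
The space $M\oplus U$ has signature $(4,l+1)$, so $T(S)$ embeds in it over
$\RR$. The codimension is at least three, so $T(S)$ embeds over every $\QQ_p$,
and hence over $\QQ$ by the Hasse--Minkowski theorem. The complement contains a
positive vector $v$. After scaling, $(v,v)=2n-2$ for an integer $n\geqslant3$.
By Witt's theorem we may assume that $v\in U$, and then
$T(S)\subset v^\perp=M\oplus\langle2-2n\rangle$. The real special orthogonal
group of $v^\perp$ is transitive on oriented positive planes, so the rational
one has dense orbits in the period domain.
\end{proof}

\section{Two families of elliptic $K3$ surfaces}

\subsection{The families and their periods}

For $K=\QQ(\omega)$ we consider the elliptic $K3$ surfaces
\begin{equation}\label{famE}
y^2=x^3+f(t),\qquad g(x,y,t)=(\omega x,y,t),
\end{equation}
where $f$ is a polynomial of degree $12$ with simple roots. For $K=\QQ(i)$ we
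consider
\begin{equation}\label{famG}
y^2=x^3+a(t^2)\,x+t\,b(t^2),\qquad g(x,y,t)=(-x,iy,-t),
\end{equation}
where $\deg a=4$ and $\deg b=5$. In the second case we put
$$\Delta(s)=a(s)^3+\tfrac{27}{4}\,s\,b(s)^2$$
and require $\Delta(t^2)$ to have $24$ simple roots, as it does for general
$a,b$. In both cases $g$ is an automorphism of the surface $S$, and all fibres
of $\pi\colon S\to\PP^1$ are irreducible.

Let $L\subset H^2(S)$ be the orthogonal complement of the fibre and the zero
section, so that $L\cong U^\perp$. Let $B\subset\PP^1$ be a nonempty affine open
subset over which $\pi$ is smooth, and put $S_B=\pi^{-1}(B)$ and
$\VV=R^1\pi_*\QQ|_B$. The kernel of $H^2(S)\to H^2(S_B)$ is spanned by the fibre
class. Hence restriction embeds $L$ in the Leray subspace
$H^1(B,\VV)\subset H^2(S_B)$.

It follows that $g^*$ satisfies $X^2+X+1=0$ on $L$ in case (\ref{famE}), and
$X^2+1=0$ in case (\ref{famG}), where $g^2$ is the elliptic involution. So $L$
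is a hermitian $K$-space of signature $(1,9)$. We normalize the action of $K$
so that it is the inclusion on $H^{2,0}(S)$. It then extends the action of
$K\subset E(S)$ on $T(S)\subset L$.

\begin{prop}\label{universal}
Every $K3$ surface whose endomorphism field contains $\omega$, respectively
$i$, is isogenous to a surface {\rm(\ref{famE})}, respectively
{\rm(\ref{famG})}.
\end{prop}

\begin{proof}
The parameter spaces have dimensions $13$ and $11$. Locally on them we have a
holomorphic period map to $\mathbb B_L$. By the Torelli theorem, the members in
one fibre of this map are isomorphic surfaces. A $K3$ surface has countably many
elliptic fibrations with section. Each of them determines its Weierstrass
equation up to an automorphism of $\PP^1$ and a rescaling, that is, up to four
parameters. So in case (\ref{famE}) the fibres have dimension at most $4$.

In case (\ref{famG}), the map $t\mapsto-t$ must be one of the finitely many
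involutions of the base that preserve the $24$ critical values. An involution
has a one-dimensional centralizer in ${\rm PGL}_2$. So the fibres have dimension
at most $2$.

In both cases the period map has rank $9$ somewhere, and its image contains a
nonempty open set $\Omega$. Lemma \ref{hermitian} embeds the transcendental
space of the given surface isometrically in $L$, taking its period to that of a
member of the family. The image is the smallest rational subspace whose
complexification contains this period. It is therefore the transcendental space
of that member.
\end{proof}

\subsection{The isotrivial family}

\begin{prop}\label{eisenstein}
The half twist of a surface {\rm(\ref{famE})} is algebraic.
\end{prop}

\begin{proof}
Let $C$ be the smooth projective curve $w^6=f(t)$. The rational map
\begin{equation}\label{product}
C\times J\dashrightarrow S,\qquad
\bigl((w,t),(\xi,\eta)\bigr)\mapsto(w^2\xi,\,w^3\eta,\,t)
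\end{equation}
is dominant and intertwines $\xi\mapsto\omega\xi$ with $g$. Pull-back gives a
$K$-linear morphism $t(S)\to h^1(C)\otimes\overline H$. It is nonzero on the
holomorphic two-form, hence injective. By (\ref{untwist}),
$(t(S)\otimes_KH)(1)$ embeds in $h^1(C)\otimes K\cong h^1(C)^{\oplus2}$.
\end{proof}

\subsection{The non-isotrivial family and a uniruled threefold}

Let $S$ be a surface (\ref{famG}). Let $W$ be a smooth projective model of the
threefold
\begin{equation}\label{W}
Y^2=X^3-3a(s)X-u-\frac{\Delta(s)}{u}
\end{equation}
on which $s$ defines a morphism to $\PP^1$. For fixed general $s$, this is the
elliptic surface $Y^2=X^3-3a\,u^4X-u^7-\Delta\,u^5$ over the $u$-line. It has two
fibres of type $II^*$, and its minimal model is a $K3$ surface.

\begin{lem}\label{map}
There is a dominant rational map $\phi\colon S\times J\dashrightarrow W$ with
$\phi^*s=t^2$.
\end{lem}

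\begin{proof}
Put $r=y/\eta$. The pair $(x,\xi)$ satisfies
$$x^3+a(t^2)\,x+t\,b(t^2)=r^2(\xi^3+\xi),$$
which defines a smooth plane cubic over $\CC(t,r)$. Its Aronhold invariants give
the following equation for its Jacobian:
$$Y^2=X^3-3a(t^2)X-r^2-\frac{\Delta(t^2)}{r^2}.$$
This is Inose's equation \cite{In}, in the form given in \cite[\S2]{KK}, for the
fibre $S_t$ and the curve $J$. A plane cubic maps onto its Jacobian by sending a
point $P$ to the class of $3P$ minus a line section. Compose this map with
$(t,r)\mapsto(s,u)=(t^2,r^2)$.
\end{proof}

\begin{lem}\label{uniruled}
The threefold $W$ is uniruled, and every class in $H^3(W)$ is generically zero.
\end{lem}

\begin{proof}
Multiply (\ref{W}) by $u$ and complete the square. This shows that $W$ is
birational to
$$z^2=\bigl(Y^2-X^3+3a(s)X\bigr)^2-4\Delta(s).$$
Homogenize $a$ and $\Delta$ to binary forms of degrees $4$ and $12$, and give
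$X$ and $Y$ the weights $2$ and $3$. Then $W$ is birational to a normal double
cover of $\PP(1,1,2,3)$ branched along a divisor of degree $e\leqslant12$. Its
canonical class is the pull-back of $\mathcal O(-7+e/2)$, which is anti-ample.
General complete intersection curves lie in its smooth locus and have negative
canonical degree, so it is uniruled by \cite{MM}.

Thus some dense open subset of $W$ has a finite \'etale cover that is an open
subset of $\mathbb A^1\times\Sigma$, with $\Sigma$ a smooth affine surface. The
pull-back of a class in $H^3(W)$ extends to $\mathbb A^1\times\Sigma$, by
means of the graph of the rational map to $W$. It vanishes because
$H^3(\mathbb A^1\times\Sigma)=0$. Taking the trace finishes the proof.
\end{proof}

\begin{prop}\label{gauss}
The half twist of a surface {\rm(\ref{famG})} is algebraic.
\end{prop}

\begin{proof}
Choose $B\subset\CC^*$ stable under $t\mapsto-t$. Let $W'\to B$ be the base
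change of $W\to\PP^1$ by $s=t^2$, and let $\tau$ be the deck involution of $W'$
over $W$. The map $\phi$ factors through a rational map
$\phi'\colon S_B\times J\dashrightarrow W'$ over $B$. After shrinking $B$, the
family $W'\to B$ is smooth, and $\phi'$ is resolved by a smooth projective family
over $B$ and has the same degree $d$ on all fibres.

For very general $t$ the curve $S_t$ is not isogenous to $J$. So the
transcendental space of $S_t\times J$ is $\VV_t\otimes H$, which is therefore
irreducible. Let $\TT$ be the subvariation of the second cohomology of $W'\to B$
whose very general stalk is the transcendental space. It is nonzero because the
fibres are birational to $K3$ surfaces. Hence
$$\phi'^*\colon\TT\longrightarrow\VV\otimes H$$
is an isomorphism of variations of Hodge structure, with inverse
$\frac1d\phi'_*$.

We use this isomorphism to transport $\tau$ to $\VV\otimes H$. Both $\tau$ and
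$g^*\otimes1$ cover $t\mapsto-t$, so they differ by an automorphism of the
variation $\VV\otimes H$. The fibration $\pi$ is not isotrivial, so the local
system $\VV$ is absolutely irreducible. Hence this automorphism is $1\otimes k$
for a Hodge endomorphism $k\in K$ of $H$. From $\tau^2=1$ and $(g^*)^2=-1$ we get
$$\tau=\pm\,g^*\otimes i.$$
The two eigenspaces of $g^*\otimes i$ on $L\otimes H$ are $L\otimes_KH$ and
$L\otimes_K\overline H$. So $\tau$ acts trivially on the image of one of them in
$H^1(B,\VV\otimes H)$. Call that eigenspace $N$. It is the realization of a
submotive of $h^3(S\times J)$.

Let $\alpha\in N$. Its restriction to $S_B\times J$ lies in the subspace
$H^1(B,\VV\otimes H)$. On this subspace, correspondences over $B$ act through the
induced maps of local systems. Pushing forward from $W'$ to $W$ and pulling back
is the operator $1+\tau$. Therefore, on $S_B\times J$,
$$\phi^*\phi_*\alpha=d(\alpha+\tau\alpha)=2d\,\alpha .$$
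The class $\phi_*\alpha\in H^3(W)$ is generically zero by Lemma \ref{uniruled}.
Since $\phi$ is dominant, $\alpha$ is generically zero as well.

By Lemma \ref{generic}, $N(1)$ is of curve type and $N^{3,0}=0$. The second
assertion excludes $N=L\otimes_K\overline H$. So $N=L\otimes_KH$, which contains
$T(S)\otimes_KH$.
\end{proof}

\section{Fixed surfaces in deformations of Hilbert schemes}

Let $p$ be $2$ or $3$, and let $S_0$ be a $K3$ surface with a symplectic
automorphism $\gamma$ of order $p$. By \cite{Ni}, $\gamma$ has $8$, respectively
$6$, fixed points, and $M_p=H^2(S_0)^\gamma$ has signature $(3,11)$, respectively
$(3,7)$. Let $n\geqslant3$. The automorphism acts on the Hilbert scheme
$X_0=S_0^{[n]}$, and for the Beauville--Bogomolov form $q$ we have
$$H^2(X_0)^\gamma=M_p\oplus\langle2-2n\rangle .$$

\begin{lem}\label{fixed}
The fixed locus of $\gamma$ in $X_0$ has a connected component $Z_0$ that is a
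$K3$ surface. The symplectic form $\sigma$ of $X_0$ satisfies
$\int_{Z_0}\sigma\bar\sigma=p\,q(\sigma,\bar\sigma)$.
\end{lem}

\begin{proof}
Near a fixed point of $S_0$, the automorphism is ${\rm diag}(\zeta,\zeta^{-1})$ in
suitable coordinates, with $\zeta$ a primitive $p$-th root of unity. Consider the
monomial subscheme given by a partition. The eigenvalues of $\gamma$ on the
tangent space to the Hilbert scheme at this point are $\zeta^{\pm h}$, where $h$
runs over the hook lengths \cite[Prop.~5.8]{Na}.

The partition $(k,k-1,\dots,1)$ has size $k(k+1)/2$ and only odd hook lengths.
The partition $(2k-1,2k-3,\dots,1)$ has size $k^2$. Its hook lengths are of the
form $c+\lfloor c/2\rfloor+1$, which is never divisible by $3$. Write $n-p$ as a
sum of three triangular numbers if $p=2$, and as a sum of four squares if $p=3$.
Placing the corresponding subschemes at distinct fixed points, we get an
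invariant subscheme $\Xi$ of length $n-p$ with no invariant first order
deformations.

Adding a free orbit to $\Xi$ defines an injective morphism from a dense open
subset of $S_0/\gamma$ to the fixed locus. Along its image the invariant tangent
space has dimension two. The fixed locus is smooth and symplectic. So the closure
$Z_0$ of the image is a connected component, has trivial canonical bundle, and is
birational to $S_0/\gamma$. Hence it is a $K3$ surface.

If $\sigma$ is induced by the form $\sigma_0$ on $S_0$, then its pull-back under
the degree $p$ map $S_0\dashrightarrow Z_0$ is $p\sigma_0$. So
$\int_{Z_0}\sigma\bar\sigma=p\int_{S_0}\sigma_0\bar\sigma_0=p\,q(\sigma,\bar\sigma)$.
\end{proof}

We use Markman's extension of Buskin's theorem \cite{Ma}: every rational Hodge
isometry between the second cohomologies of two projective manifolds of
$K3^{[n]}$ type is induced by an algebraic correspondence.

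\begin{prop}\label{partner}
Let $S$ be a $K3$ surface with $\rho(S)\geqslant9$ if $p=2$, and with
$\rho(S)\geqslant13$ if $p=3$. Then there are a $K3$ surface $Z$ and an algebraic
Hodge similitude $T(S)\to T(Z)$ of multiplier $p$.
\end{prop}

\begin{proof}
Take $n$ from Lemma \ref{quadratic} applied to $M_p$. The Kuranishi family of
$X_0$ is universal, so $\gamma$ acts on it. Let $D$ be the fixed locus in its
base. By the local Torelli theorem \cite{Be}, $D$ is an open subset of the period
domain of $H^2(X_0)^\gamma$. Over $D$ the automorphism acts on every fibre $X_b$,
and its fixed locus is smooth and proper over $D$. So, after shrinking $D$, the
surface $Z_0$ deforms to a family of possibly non-projective $K3$ surfaces
$Z_b\subset X_b$.

The quadratic form $x\mapsto\int_{Z_b}x^2$ on $H^2(X_0)^\gamma$ does not depend on
$b$. It vanishes on the periods of all $X_b$, which fill an open subset of the
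irreducible quadric $q=0$. It is therefore a multiple of $q$, and by Lemma
\ref{fixed} it equals $p\,q$.

By Lemma \ref{quadratic} we can choose $b\in D$ with a Hodge isometry
$T(S)\to T(X_b)$. The complement of $T(X_b)$ contains a rational class of
positive square, so $X_b$ is projective \cite{Hu1}. Hence $Z=Z_b$ is projective
too. The natural identification $T(S)=T(S^{[n]})$ is induced by the universal
subscheme. By Witt's theorem our isometry extends to a Hodge isometry
$H^2(S^{[n]})\to H^2(X_b)$, which is algebraic by Markman's theorem. Compose it
with restriction to $Z$. The composite multiplies the form by $p$, and it maps the
irreducible Hodge structure $T(S)$ onto $T(Z)$.
\end{proof}

\section{Proof of the main results}\label{proofs}

\subsection{Two factors}

\begin{prop}\label{all}
If $K\subset E(S)$, then the half twist of $S$ is algebraic.
\end{prop}

\begin{proof}
The property is invariant under isogeny. So it follows from Propositions
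\ref{universal}, \ref{eisenstein} and \ref{gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the K\"unneth formula and the Lefschetz $(1,1)$ theorem, it suffices to treat a
nonzero Hodge morphism $\varphi\colon T(S)\to T(S')$. It is an isomorphism, so
$E(S')=E(S)$ contains $K$. Both half twists are algebraic by Proposition
\ref{all}, and $\varphi$ is algebraic by Lemma \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{similitudes}]
Let $\varphi$ have multiplier $p\in\{2,3\}$, and let $\psi\colon T(S)\to T(Z)$ be
given by Proposition \ref{partner}. Then $\varphi\psi^{-1}$ is a Hodge isometry,
so it is algebraic by Buskin's theorem. Hence $\varphi=(\varphi\psi^{-1})\psi$ is
algebraic. If $\varphi$ has multiplier $6$, take $\psi$ of multiplier $2$. Then
$\rho(Z)=\rho(S)$ and $\varphi\psi^{-1}$ has multiplier $3$, so the previous case
applies to it.
\end{proof}

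\subsection{Arbitrarily many factors}

Call an object of $\M$ a {\it CM motive} if it lies in the Tannakian subcategory
generated by an abelian variety of CM type. The following lemma is proved in
Section \ref{appendix}.

\begin{lem}\label{det}
Let $K=\QQ(\omega)\subset E(S)$. Then the top exterior power $\det_Kt(S)$ is a CM
motive.
\end{lem}

\begin{proof}[Proof of Theorem \ref{many}]
If $S_j$ satisfies (i), then $(t(S_j)\otimes_KH)(1)$ is of curve type and has
commutative Mumford--Tate group. So it is the $h^1$ of an abelian variety of CM
type, and $t(S_j)$ is a CM motive by (\ref{untwist}).

Now let $K=\QQ(\omega)$. Among the remaining surfaces, let $t_1,\dots,t_l$
represent the isomorphism classes of the motives $t(S_j)$. Their realizations
$T_1,\dots,T_l$ have $K$-dimensions at least two. By Theorem \ref{main} they are
pairwise non-isomorphic Hodge structures. Choose an abelian variety $A'$ of CM
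type whose motive generates $h(A)$, the Tate motive, the motives of the surfaces of
type (i), and all $\det_Kt_j$. This is possible by Lemma \ref{det}.

Let $G$ be the Tannaka group of $h^1(A')\oplus\bigoplus_jt_j$, and let
$\MT\subset G$ be the Mumford--Tate group. Algebraic classes are the invariants of
$G$ and Hodge classes are the invariants of $\MT$. So it suffices to prove that
$\MT=G$.

By \cite{O1} the Hodge conjecture holds for all powers of $A'$. Hence $G$ and $\MT$
have the same image in ${\rm GL}(H^1(A'))$, namely a torus. The kernel of $G$ on
$H^1(A')$ acts on each $T_j$ by $K$-linear isometries of determinant one. It is
therefore contained in $\prod_j{\rm SU}(T_j)$. It remains to show that the derived
group of $\MT$ is this entire product.

By \cite{Za} the derived group surjects onto every ${\rm SU}(T_j)$, and these
groups have absolutely simple Lie algebras. Suppose that it is not the entire
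product. Then Goursat's lemma gives $j\ne j'$ and an $\MT$-equivariant isomorphism
$\mathfrak{su}(T_j)\cong\mathfrak{su}(T_{j'})$. Extending scalars to $K$ gives
$\mathfrak{sl}_K(T_j)\cong\mathfrak{sl}_K(T_{j'})$. This isomorphism is induced by a
$K$-linear isomorphism $\theta$ from $T_j$ to $T_{j'}$ or to its $K$-dual. In
dimension two we may take the target to be $T_{j'}$.

After extension of scalars along $K\subset\CC$, the map $\theta$ intertwines the
Hodge cocharacters up to a scalar cocharacter. On both $T_j\otimes_K\CC$ and
$T_{j'}\otimes_K\CC$ the weights are $(2,1,\dots,1)$. In dimension at least three
these are not a translate of their negatives, so the target is again $T_{j'}$.
Since the weights agree, the scalar cocharacter is trivial. Thus $\theta$ preserves
the Hodge decomposition on this summand, and by complex conjugation on the other
one. So $T_j\cong T_{j'}$ as Hodge structures, a contradiction.
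\end{proof}

\section{Appendix}\label{appendix}

The argument below is the symmetric product construction used by Schoen
\cite{Sc} for Weil classes.

\begin{proof}[Proof of Lemma \ref{det}]
By Proposition \ref{universal} and Buskin's theorem we may assume that $S$ is a
surface (\ref{famE}), with $f=\prod_{\nu=1}^{12}(t-t_\nu)$. The map (\ref{product})
is birationally the quotient by $\mu_6$. Let $V\subset h^1(C)$ be the summand on
which $\mu_6$ acts by its two faithful characters. Each of these characters has
multiplicity $12-2=10$. For a suitable identification of the algebra generated by
$\mu_6$ on $V$ with $K$, we have
$$\bigl(h^1(C)\otimes h^1(J)\bigr)^{\mu_6}=V\otimes_K\overline H .$$
This motive contains $t(S)$. It has $h^{2,0}=1$, because invariant two-forms
descend to $S$. So it is the sum of $t(S)$ and copies of $K(-1)$, and it suffices
to show that $\det_KV$ is a CM motive.

Let $N$ be the kernel of the product map $\mu_6^{10}\to\mu_6$. The classes of
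$\det_KV\subset h^{10}(C^{10})$ are invariant under $N$. They are also invariant
under the symmetric group $\mathfrak S_{10}$, by the sign rule for classes of odd
degree. So they come from the normal variety
$$Q=C^{10}/(N\rtimes\mathfrak S_{10}).$$

This variety is a cover of degree six of ${\rm Sym}^{10}\PP^1=\PP^{10}$, the space
of polynomials $P$ of degree at most $10$ up to scalars. Let $\ell_0(P)$ be the
coefficient of $t^{10}$, and put $\ell_\nu(P)=P(t_\nu)$. The function
$w_1\cdots w_{10}$ on $Q$ satisfies
$$(w_1\cdots w_{10})^6=\ell_1\cdots\ell_{12}/\ell_0^{12},$$
so it generates the function field of $Q$ over that of $\PP^{10}$.

The forms $\ell_1,\dots,\ell_{12}$ satisfy a single linear relation,
$\sum_\nu\ell_\nu/f'(t_\nu)=0$. Let $F\subset\PP^{11}$ be the Fermat hypersurface
$\sum_\nu z_\nu^6/f'(t_\nu)=0$. The equations $\ell_\nu=z_\nu^6$ define a finite
morphism $F\to\PP^{10}$. On $F$ the function $z_1\cdots z_{12}/\ell_0^2$ is a sixth
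root of $\ell_1\cdots\ell_{12}/\ell_0^{12}$. Hence the morphism lifts to a finite
surjection $F\to Q$.

Since $Q$ is the quotient of a smooth variety by a finite group, pushing forward to
$Q$ and pulling back to $F$ is an algebraic correspondence. It is injective on
invariant classes. So $\det_KV$ is a summand of $h^{10}(F)$. By the inductive
structure of Fermat varieties \cite{SK}, $h(F)$ lies in the Tannakian category
generated by the Fermat curve of degree six. The Jacobian of that curve is of CM
type, which completes the proof.
\end{proof}

\end{document}
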